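\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bO}{{\cal O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\mis}{\mathrm{mis}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Fully Dynamic $(1+\eps)$-Approximate Oracles for All-Pairs Mincuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an undirected unweighted multigraph that undergoes insertions and failures of edges, and never has more than $m$ vertices or $m$ edges. We study the following all-pairs problem.

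Maintain a data structure that, given any two vertices $s$ and $t$, returns the current value of the $(s,t)$-mincut within a factor $1\pm\eps$.

As far as we know, every published solution with sublinear update and query time on general graphs either loses at least a logarithmic factor or handles only small mincut values. For arbitrary constants $\eps,\delta>0$ we obtain the following.
\begin{enumerate}
\item A fully dynamic oracle with $\bO(m^{\delta})$ expected amortized update time. It returns a $(1\pm\eps)$-approximate value for any pair in $\bO(\log\log m)$ worst-case time, however large that value is. The answers are always correct, and the bounds hold against an adaptive adversary.
\item A sensitivity oracle of size $\bO(m^{1+\delta})$ for any number $f$ of failures and insertions. It absorbs them in $\bO(fm^{\delta})$ expected time, and then answers every pair with the same accuracy and query time.
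\end{enumerate}
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected unweighted multigraph on $n$ vertices. The value $c_{s,t}$ of an $(s,t)$-mincut is the least number of edges whose removal separates $s$ from $t$. When $G$ is fixed, a Gomory-Hu tree \cite{GH} holds these values for all pairs, and any one of them can be looked up in constant time. We ask whether such lookups remain possible while $G$ keeps changing. The operations to be supported are the following.
\begin{itemize}
\item \textsc{Insert}$(x,y)$ and \textsc{Delete}$(x,y)$: add or remove one edge.
\item \textsc{Value}$(s,t)$: return a number between $(1-\eps)c_{s,t}$ and $(1+\eps)c_{s,t}$.
\end{itemize}
There are two obstacles. One update can double the value of every pair, as happens when a path is closed into a cycle. So the values cannot be kept explicitly. Also, $c_{s,t}$ can be polynomially large. So a fast query cannot inspect even one cut or one flow.

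\paragraph{Previous Results:}
Baswana and Pandey \cite{BP} solved the exact problem for a single failure or insertion, with $\bO(n^2)$ space and constant query time. They asked for better trade-offs between space and time, and for oracles that tolerate several updates. They also pointed to the dynamic all-pairs problem. For a single update, $\bO(n)$ space with $\bO(n)$ query time is now known \cite{BKP,BPP}.

The table lists fully dynamic all-pairs results. Those in rows two to four also allow capacities.
\begin{center}
\begin{tabular}{llll}
\hline
Approximation & Update time & Query time & Reference\\
\hline
exact, only for values $(\log n)^{o(1)}$ & $n^{o(1)}$ & $n^{o(1)}$ & \cite{JS}\\
$n^{o(1)}$ & $n^{o(1)}$ & $\tilde\bO(1)$ & \cite{GRST,BCK24}\\
$\tilde\bO(\log n)$ & $\tilde\bO(n^{2/3})$ & $\tilde\bO(n^{2/3})$ & \cite{CGHPS}\\
polylogarithmic & $\tilde\bO(n^{\delta})$ & $\tilde\bO(n^{\delta})$ & \cite{GHKMZ}\\
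$1\pm\eps$ & $\bO(m^{\delta})$ & $\bO(\log\log m)$ & this paper\\
\hline
\end{tabular}
\end{center}
In simple graphs, exact values can be maintained in $n^{3/2+o(1)}$ time per update \cite{KK}.

\paragraph{Our Contribution:}
Let $m$ bound the number of vertices and the number of edges at all times. Fix any constants $\eps,\delta>0$.
\begin{enumerate}
\item {\bf Fully dynamic:} We support updates in $\bO(m^\delta)$ expected amortized time and \textsc{Value} in $\bO(\log\log m)$ worst-case time (Theorem \ref{thm:main}). Randomness affects only the running time.
\item {\bf Any number of failures:} The same structure is an all-pairs sensitivity oracle of size $\bO(m^{1+\delta})$ that handles $f$ updates in $\bO(fm^\delta)$ expected time (Theorem \ref{thm:sens}). This answers the $(1\pm\eps)$-approximate versions of both closing questions of \cite{BP}.
\end{enumerate}

\begin{remark}
The exact dynamic problem is not settled here, and an update changes one unit of capacity. The hidden constants grow very fast with $1/\eps$ and $1/\delta$.
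\end{remark}

\paragraph{Related Work:}
Accuracy $1\pm\eps$ has been reached for one pair under insertions \cite{BCK23inc}, and for all pairs when the updates are all of one kind \cite{GKPZZ}. Vertex sparsifiers of size cubic in the terminal capacity appear in \cite{Chu,KW}.

We use several known ideas. Expander hierarchies that are updated in a few batches come from \cite{NSW,GRST,JS}. Conditioning on a few random variables to remove correlations is familiar from \cite{RT}. Lemma \ref{lem:average} is a mincut analogue, and it is close in spirit to the anti-isolation lemma \cite{PW}. The process in Lemma \ref{lem:collar} is modelled on the inverse mean curvature flow \cite{HI}. Appendix \ref{app} passes from cuts to metrics by multiplicative weights as in \cite{Rac,Mad}, and uses portals as in \cite{Tal}. Its routing analysis follows the treatment of length-constrained expanders in \cite{HHT,BHHT}.

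\paragraph{Overview of our results:}
Fix a threshold $k$. It is enough to estimate $\min(k,c_{s,t})$ within $\eps k$. We maintain a constant number of graphs. A lookup turns a query in one graph into a query in the next, and the last graph has no edges.

The main insight concerns a region with $\bO(k)$ outgoing edges. The rest of the graph can act on such a region in exponentially many ways. However, once the sides of a few random vertices of the region are fixed, most of its pairs barely feel the outside. As a result, $\bO(\log m)$ representatives can stand in for all vertices and all pairs of the region, \emph{whatever happens outside it}.

We find such regions in the Gomory-Hu trees of the pieces of an expander decomposition. Updates damage these trees. We show that the damage can be confined to a small set, outside which the old tree remains almost correct. In this way every query is transformed into a query on a small set of representatives. Finally we contract the graph so that it shrinks by a polynomial factor, while the mincuts between representatives grow by a factor of at most $1+\eps$. This gives the next graph.

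\paragraph{Organization of the paper:}
Section \ref{sec:prelim} collects notation and known tools. Section \ref{sec:regions} constructs the representatives of a region, and Section \ref{sec:damage} confines the damage in an expander. Section \ref{sec:transform} transforms the queries, and Section \ref{sec:compact} contracts the graph. Section \ref{sec:final} assembles the oracles. One static lemma is proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

For disjoint $A,B\subseteq V$, let $c(A,B)$ count the edges between them, and let $c(A)=c(A,V\setminus A)$. A subscript names the graph when needed. The sum of degrees in $A$ is $\vol(A)$. An edge \emph{touches} $A$ if it has an end in $A$. A \emph{weight} is a nonnegative function on vertices, extended to sets by summation. A graph is a \emph{$\phi$-expander} if $c(A)\ge\phi\min(\vol(A),\vol(V\setminus A))$ for all $A$. A \emph{batch} of size $B$ is a set of $B$ edge updates. It may introduce new vertices.

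\subsection{Parameters}
We fix constants $\eps,\gamma>0$ and $b$, with $1/\gamma$ an integer. Each structure in Sections \ref{sec:damage}--\ref{sec:compact} receives at most $b$ batches after its initialization. All graphs have at most $M$ vertices and $M$ edges, where $M$ is sufficiently large in terms of the constants. We also fix an integer $h\le M$.

We write $x\lesssim y$ if $x\le M^{c\gamma}y$ for an \emph{absolute} constant $c$. This absorbs factors $M^{o(1)}$ and all constants that depend on $\eps,\gamma,b$. \emph{Local time $x$} means time $\lesssim h^{\bO(1)}x$, with an absolute exponent, besides the time to read the input.

\subsection{Known tools}
All three tools are deterministic.
\begin{fact}[\cite{BCK23,AKL}]\label{fact:flow}
In a graph with $m$ edges and polynomially bounded integer capacities, an $(s,t)$-mincut and a Gomory-Hu tree can be computed in $m^{1+o(1)}$ time.
\end{fact}
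Each edge of a Gomory-Hu tree defines a cut whose value is the weight of that edge, and $c_{s,t}$ is the least weight on the tree path from $s$ to $t$. After near-linear preprocessing it can be read off with one LCA query (see \cite{BP}).
\begin{fact}[\cite{CGL}]\label{fact:dec}
For any $\phi\in(0,1]$, a graph with $m$ edges can be partitioned in $m^{1+o(1)}$ time into connected induced $\phi$-expanders with at most $\phi m^{1+o(1)}$ edges between them.
\end{fact}
\begin{fact}[\cite{SW}]\label{fact:prune}
Let $H$ be a $\phi$-expander, possibly with loops, and let $F$ be a set of its edges. In $\bO(|F|\phi^{-2}\log M)$ time we can find a set $X$, possibly all of $V(H)$, with $\phi\,\vol(X)+c(X)=\bO(|F|)$ such that $H-F-X$ is a $\phi/6$-expander.
\end{fact}

\subsection{Transformations of a query}
Fix an integer $k\ge1$. Let $\lambda(s,t)=\min(k,c_{s,t})$ and $\lambda(s,s)=k$.

\begin{definition}[Transformation]
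Let $T$ be a set of vertices, called \emph{representatives}. A \emph{transformation} of $(s,t)$ with error $\eta$ is a triple $(a,s',t')$ such that
\[|\lambda(s,t)-\min(a,\lambda(s',t'))|\le\eta,\]
where either $s'=t'$, or $s'\in T$ and $t'\in T\cup\{t\}$. If $s'=t'$ we simply say that we \emph{answer} $a$.
\end{definition}

\begin{lemma}\label{lem:proxy}
If $p\in T$, $\lambda(s,p)\ge a-\eta$ and $\lambda(s,t)\le a+\eta$, then $(a,p,t)$ is a transformation of $(s,t)$ with error $2\eta$.
\end{lemma}
\begin{proof}
No cut of value below $a-\eta$ separates $s$ from $p$. Hence $\min(a-\eta,\lambda(s,t))=\min(a-\eta,\lambda(p,t))$. Both $\lambda(s,t)$ and $\min(a,\lambda(p,t))$ exceed this number by an amount in $[0,2\eta]$.
\end{proof}

\section{Insights into regions with a small boundary}\label{sec:regions}

\begin{definition}[Table]
A \emph{table} for $Y\subseteq V$ is a set of representatives together with a lookup structure. Given $s\in Y$ and any $t\ne s$, it returns a transformation of $(s,t)$ in constant time. The error must be $\bO(\eps k)$ in every graph that has the same edges touching $Y$ as $G$.
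\end{definition}
If $x$ edges touching $Y$ are updated later, the error grows by at most $2x$. We first build tables for sets with at most $3k$ outgoing edges.

\subsection{Screening by a few vertices}
Fix $Q\subseteq V$ with $c(Q)\le3k$. The edges leaving $Q$ are its \emph{ports}. Let $\Pi$ be the set of ports, and $\Pi(X)$ the set of ports touching $X\subseteq Q$. Let $c_Q$ be the cut function of $G[Q]$. For $A\subseteq\Pi$ put
\[\cost(X,A)=c_Q(X)+|A\sd\Pi(X)|.\]
This counts the edges touching $Q$ in a cut $S$ that has $S\cap Q=X$ and contains the outer ends of exactly the ports in $A$.

A \emph{probe} $o$ is a vertex $(s)$ of $Q$, or an ordered pair $(s,t)$ of distinct vertices of $Q$. Its vertex set is $V(o)$. Let $\val_o(A)$ be the minimum of $k$ and of $\cost(X,A)$ over all $X$ with $X\cap V(o)=\{s\}$. For a query $(s,t)$ with $s\in Q$, take $o=(s,t)$ if $t\in Q$, and $o=(s)$ otherwise. Then
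\begin{equation}\label{eq:outside}
\lambda(s,t)=\min\Bigl(k,\ \min_{A\subseteq\Pi}\bigl(\val_o(A)+\mathrm{out}(A)\bigr)\Bigr).
\end{equation}
Here $\mathrm{out}(A)\in[0,\infty]$ is the least value of a cut of $G-Q$ that realizes $A$ and avoids $t$. So a probe may be replaced by any probe of the same kind whose function $\val$ is uniformly close to its own.

Let $P\subseteq Q$. Call $\sigma\subseteq P$ \emph{cheap} if some $X$ with $X\cap P=\sigma$ has $c_Q(X)\le k$. For a cheap $\sigma$ and for $\beta\subseteq V(o)$, define
\[F_{o,\sigma}(A,\beta)=\min_{X:\,X\cap P=\sigma}\Bigl(\cost(X,A)+k\,|(X\cap V(o))\sd\beta|\Bigr)\le6k.\]
Then $\val_o(A)=\min(k,\min_\sigma F_{o,\sigma}(A,\{s\}))$, where $\sigma$ ranges over the cheap sets.

The function $F=F_{o,\sigma}$ is the terminal cut function of a graph, with one terminal for each port and one terminal joined by $k$ edges to each vertex of $o$. So it is submodular. Consequently
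\[J(A,\beta)=F(A,\emptyset)+F(\emptyset,\beta)-F(\emptyset,\emptyset)-F(A,\beta)\]
is nonnegative and nondecreasing in both arguments. The \emph{influence} on $o$ given $P$ is the maximum of $J(\Pi,V(o))$ over all cheap $\sigma$. We say that $P$ \emph{screens} $o$ if the influence is at most $\eps k$. The \emph{type} of $o$ consists of $|V(o)|$ and the integers $\lfloor F_{o,\sigma}(\emptyset,\{s\})/(\eps k)\rfloor$ for all cheap $\sigma$. If $|P|$ is constant, there are constantly many types, and a constant number of mincut computations give the influence and the type.

\begin{lemma}\label{lem:type}
If $P$ screens two probes $o,o'$ of the same type, then $|\val_o(A)-\val_{o'}(A)|\le3\eps k$ for every $A$.
\end{lemma}
\begin{proof}
Fix a cheap $\sigma$ and let $F=F_{o,\sigma}$. Put $u=F(A,\emptyset)-F(\emptyset,\emptyset)$. Since $0\le J\le\eps k$, the difference $F(A,\beta)-F(\emptyset,\beta)$ lies in $[u-\eps k,u]$ for every $\beta$. Hence $f(A)-f(\emptyset)$ lies in the same interval, where $f(A)=\min_\beta F(A,\beta)$. So $F(A,\{s\})$ is within $\eps k$ of $F(\emptyset,\{s\})+f(A)-f(\emptyset)$. The function $f$ does not depend on the probe. The same estimate holds for $o'$, and equality of types adds at most $\eps k$. Now minimize over $\sigma$.
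\end{proof}

The next lemma says that screening is the typical case.

\begin{lemma}\label{lem:average}
There is a constant $j=j(\eps)$ with the following property. For any probes $o_1,\dots,o_j$, at least half of the indices $i$ are such that $P_i=\bigcup_{i'\ne i}V(o_{i'})$ screens $o_i$.
\end{lemma}
\begin{proof}
Let $J_i$ be the influence on $o_i$ given $P_i$, and fix a cheap set attaining it. Let $X_i$ attain $F(\emptyset,\emptyset)$, let $X_i'$ attain $F(\Pi,V(o_i))$, and put $D_i=X_i\sd X_i'$. Then $c_Q(D_i)\le12k$ and $D_i\cap P_i=\emptyset$.

Take any $Z\subseteq Q\setminus V(o_i)$, and exchange the parts of $X_i$ and $X_i'$ that lie in $Z$. Use the modified $X_i$ as a candidate for $F(\Pi,\emptyset)$, and the modified $X_i'$ as a candidate for $F(\emptyset,V(o_i))$. Compare the sum of the two costs before and after. The terms for $V(o_i)$ do not change. An edge of $G[Q]$ can contribute more only if it joins $D_i\cap Z$ to $D_i\setminus Z$. A port can contribute more only if it touches $D_i\setminus Z$. Therefore
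\begin{equation}\label{eq:swap}
J_i\le2c_Q(D_i\cap Z,D_i\setminus Z)+2|\Pi(D_i\setminus Z)|.
\end{equation}

Let $g(v)$ be the number of indices $i$ with $v\in D_i$. For an integer $\rho\ge1$ let $Z_\rho=\{v:g(v)>\rho\}$. A vertex of a probe has $g\le1$, so $Z_\rho$ may be used in \eqref{eq:swap} for every $i$. A vertex outside $Z_\rho$ lies in at most $\rho$ of the sets $D_i$. Summing \eqref{eq:swap} thus gives
\[\sum_iJ_i\le2\rho\,(c_Q(Z_\rho)+3k).\]
Moreover $\sum_\rho c_Q(Z_\rho)\le\sum_ic_Q(D_i)\le12jk$. Since $\sum_{\rho\le q}1/\rho\ge\ln q$, some $\rho\le q$ has $\rho\,c_Q(Z_\rho)\le12jk/\ln q$. The average of the $J_i$ is therefore at most $24k/\ln q+6qk/j$. Choose $q$ and then $j$ so that this is at most $\eps k/2$, and apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:region}
If $c(Q)\le3k$ and $\vol(Q)\lesssim hk$, then a table for $Q$ with $\bO(\log M)$ representatives can be built in expected local time $k$.
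\end{lemma}
\begin{proof}
Answer $0$ to any query that involves a vertex of $Q$ of degree below $\eps k$. The other vertices form $\lesssim h^2$ probes.

Sample $j-1$ probes independently and uniformly from those not yet handled, and let $P$ be their vertex set. By Lemma \ref{lem:average} and symmetry, $P$ screens a further random unhandled probe with probability at least $1/2$. So with probability at least $1/3$, it screens a quarter of the unhandled probes. We test this directly and resample until it holds. Among the screened probes we pick one of each type, and make its vertices representatives. Every screened probe is handled by storing a pointer to the picked probe of its type.

After $\bO(\log M)$ successful rounds, no probe is left. A query follows the pointer of its probe and uses $a=k$. By Lemma \ref{lem:type} and \eqref{eq:outside}, the error is at most $3\eps k$.
\end{proof}
This sampling is the only use of randomness in the paper.

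\subsection{Regions with more ports}
Let $Y$ satisfy $c(Y)\lesssim k$ and $\vol(Y)\lesssim hk$, and let $H=G[Y]$. Compute a Gomory-Hu tree of $H$, contract its edges of weight at least $k$, and root it anywhere.

We mark nodes from the bottom up. A node is marked if more than $\eps k$ ports of $Y$ touch its subtree, not counting the subtrees of marked proper descendants. Then we mark the root and close the marked set under LCA. There are $\bO(1+c(Y)/(\eps k))\lesssim1$ marked nodes. One vertex from each becomes a representative.

Let $Q$ be the vertex set of a component of unmarked nodes. At most $\eps k$ ports of $Y$ touch it. One tree edge joins it to a marked parent, and at most one joins it to a marked child. A query $(s,t)$ falls into one of three cases.
\begin{enumerate}
\item \emph{The vertex $s$ is in a marked node with representative $p$.} Then $\lambda(s,p)=k$, and $(k,p,t)$ has no error.
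\item \emph{It is in a component $Q$ with no marked child.} Every tree edge inside or directly above $Q$ cuts off a subset of $Q$. This cut gains at most $\eps k$ edges in passing from $H$ to the whole graph. If $t\in Q$, we can therefore answer $\lambda_H(s,t)$. If $t\notin Q$, let $p$ represent the parent of $Q$ and let $a=\lambda_H(s,p)$. The lightest tree edge between $s$ and $p$ shows that $\lambda(s,t)\le a+\eps k$. We return $(a,p,t)$, which is valid by Lemma \ref{lem:proxy}.
\item \emph{It is in a component $Q$ with a marked child.} Then $c(Q)\le2k+\eps k\le3k$, and we use Lemma \ref{lem:region}. Such components are no more numerous than the marked nodes.
\end{enumerate}
We have proved the following.

\begin{theorem}\label{thm:table}
If $c(Y)\lesssim k$ and $\vol(Y)\lesssim hk$, then a table for $Y$ with $\lesssim1$ representatives can be built in expected local time $k$.
\end{theorem}

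\section{Insights into damaged expanders}\label{sec:damage}

In the first two subsections, $H=(U,E_H)$ is a connected $1/h$-expander with at least one edge, and $\tau=\deg_H/h$.

\subsection{A collar around the damage}
The following lemma surrounds a weight $\nu$ by many nested cuts. A set of small volume and small boundary meets a typical one of them in few edges.

\begin{lemma}\label{lem:collar}
Let $\tilde H$ be a spanning subgraph of $H$, let $\nu$ be a weight of total $B$, and let $\eta>0$ be a constant. In local time $B$ we can compute $\psi:U\to[0,1]$ such that $\tau(\{\psi>0\})+\sum_{uv\in\tilde H}|\psi(u)-\psi(v)|=\bO(B)$, and for every $D\subseteq U$,
\[\sum_{uv\in\tilde H[D]}|\psi(u)-\psi(v)|+\sum_{v\in D}(1-\psi(v))\nu(v)\le\eta\,(c_{\tilde H}(D)+\tau(D)).\]
\end{lemma}
\begin{proof}
Let $\Gamma=\lceil2/\eta\rceil$. We maintain a fractional flow in $\tilde H$ with unit capacities. Vertex $v$ has a sink of capacity $\tau(v)$ and a supply $\mu(v)$, initially $\Gamma\nu(v)$. We perform $\Gamma h$ rounds.

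A round first augments the flow until no residual path with at most $h$ edges leads from unsent supply to a sink that is not full. Let $X^i$ be the set of vertices within residual distance $i$ of unsent supply. All sinks in $X^h$ are full, so $\vol_H(X^h)\le h\mu(U)$. Hence for some $i<h$, at most $\mu(U)$ of the edges leaving $X=X^i$ have outward residual capacity. The others carry one unit outward, and the net outflow is at most $\mu(U)$. So $c_{\tilde H}(X)\le3\mu(U)$. The round ends by adding $1/h$ to the supply at the outer end of each edge leaving $X$.

Each round multiplies $\mu(U)$ by at most $1+3/h$. Thus $\mu(U)\le e^{3\Gamma}\Gamma B$ throughout. Let $\psi(v)$ be the fraction of rounds in which $v\in X$. Full sinks stay full, so the first claim follows.

Let $D_1=\{v\in D:\psi(v)<1\}$. In the last round in which $v\in D_1$ was outside $X$, it had sent all its supply, and after that it received at most $\tau(v)$. The supply sent from $D$ is at most $c_{\tilde H}(D)+\tau(D)$. So $\mu(D_1)\le c_{\tilde H}(D)+2\tau(D)$ at the end. On the other hand, $\mu(D_1)$ started at $\Gamma\nu(D_1)$, and each edge $uv$ inside $D$ added at least $\Gamma|\psi(u)-\psi(v)|$ to it. This gives the second claim.

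A round takes $\bO(h)$ blocking flows. These scan only the edges of vertices with full sinks, whose volume is $\bO(hB)$.
\end{proof}

\subsection{The interior of an expander}
Now $H$ receives one initial batch that deletes nothing, and then at most $b$ further batches. Here a batch deletes edges and raises a weight $\nu$, called the \emph{damage}, which starts at zero. Deleting an edge raises $\nu$ by one at both its ends. Further increases are arbitrary. The size of a batch is the total increase, which we assume is at most $M^2$. Let $c'$ be the cut function of the surviving edges, and put $C_b=2\cdot6^b$.

\begin{lemma}\label{lem:interior}
We can maintain a shrinking set $I\subseteq U$, called the \emph{interior}, for which there is always a set $I^+\supseteq I$ with the following properties.
\begin{enumerate}
\item A batch of size $B$ takes local time $B$. The set $W$ that it \emph{releases} from $I$ satisfies $\tau(W)+\nu(W)+c_H(W)\lesssim B$.
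\item Every $D\subseteq U$ has $\nu(D\cap I)+c_H(D\cap I,U\setminus I)\lesssim c_H(D)+\tau(D)$.
\item For every $S\subseteq U$, possibly after replacing $S$ by $U\setminus S$, there is a set $D$ with $S\cap I\subseteq D\subseteq S\cap I^+$ such that
\[\tau(D)\le C_b\,c'(S)\quad\text{and}\quad c'(D,S\setminus D)+\nu(D)\le\eps\,c'(S).\]
\item For every $D\subseteq U$ there is a set $D^-$ with $D\cap I^+\subseteq D^-\subseteq D$ such that
\[c'(D^-,D\setminus D^-)+\nu(D^-)\le(\eps/C_b)(c_H(D)+\tau(D)).\]
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The algorithm.} Initially $I=U$. For pruning only, give each vertex loops that double its degree. Apply Fact \ref{fact:prune} to the deletions of each batch, and let $U^\circ$ be the set of vertices not pruned so far. Let $\tilde H$ be $H$ without the deleted edges and without the edges leaving pruned sets. The loops persist, so for every $D\subseteq U^\circ$,
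\begin{equation}\label{eq:small}
\min(\tau(D),\tau(U^\circ\setminus D))\le C_b\,c_{\tilde H}(D).
\end{equation}

We keep a weight $\tilde\nu\ge\nu$, and process a batch in \emph{steps}. In the first step, $\tilde\nu$ receives the increase of $\nu$, and also one unit at both ends of each edge removed by pruning. In every step we apply Lemma \ref{lem:collar} to the current $\tilde H$ and to the increase of $\tilde\nu$ in that step. We choose $\theta\in(0,1/3)$ that minimizes the cut of $Z=\{\psi>\theta\}$ in $\tilde H$. In the first step we add the newly pruned set to $Z$. Then we remove $Z$ from $I$. Some edges of $H$ may now leave $I$ for the first time. If so, another step follows, which raises $\tilde\nu$ by $M^{-\gamma}$ at the end in $I$ of each such edge. Between batches we therefore have
\begin{equation}\label{eq:inv}
\tilde\nu(v)\ge M^{-\gamma}c_H(\{v\},U\setminus I)\qquad\text{for all }v\in I.
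\end{equation}

\emph{Trimming a set.} We shall see that there are at most $N_0=(b+1)(4/\gamma+3)$ steps in all. We choose $\eta$ sufficiently small in terms of $N_0$, $C_b$ and $\eps$. Let $I^+$ consist of the vertices with $\psi\le2/3$ in every step.

Fix one of the intervals $(1/3,2/3)$ and $(2/3,1)$. Consider step $i$, with its graph $\tilde H_i$, its increase $\nu_i$ and its function $\psi_i$. Given a set $D_i$, draw $\theta$ uniformly from the interval and let $D_{i-1}=\{v\in D_i:\psi_i(v)\le\theta\}$. An edge $uv$ is split with probability at most $3|\psi_i(u)-\psi_i(v)|$. A vertex $v$ is kept with probability at most $3(1-\psi_i(v))$. So for some $\theta$,
\[c_{\tilde H_i}(D_{i-1},D_i\setminus D_{i-1})+\nu_i(D_{i-1})\le3\eta\,(c_{\tilde H_i}(D_i)+\tau(D_i)).\]
Since $\nu_i$ counts the edges removed in step $i$, the left side also bounds $c_{\tilde H_{i-1}}(D_{i-1})-c_{\tilde H_i}(D_i)$. Start from any set $D$ and apply this from the latest step back to the first. At any moment within the first $N_0$ steps, we get $D^-\subseteq D$ with
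\begin{equation}\label{eq:trim}
c_{\tilde H}(D^-,D\setminus D^-)+\tilde\nu(D^-)\le\frac{\eps}{2C_b}\,(c_{\tilde H}(D)+\tau(D)).
\end{equation}
The first interval gives $D\cap I\subseteq D^-\subseteq I^+$. The second gives $D^-\supseteq D\cap I^+$. In particular,
\begin{equation}\label{eq:dom}
\tilde\nu(D\cap I)\le c_{\tilde H}(D)+\tau(D).
\end{equation}

\emph{The four properties.} Suppose a step raises $\tilde\nu$ by $\beta$ in total. Then $\tau(Z)$ is $\bO(\beta)$, and so is the cut of $Z$ in the graph $\tilde H$ from before the step. By \eqref{eq:dom} before the step, $\tilde\nu(Z\cap I)=\bO(\beta)$. Every edge of $H$ missing from $\tilde H$ is counted by $\tilde\nu$. So only $\bO(\beta)$ edges of $H$ join $Z\cap I$ to $I\setminus Z$. The next step therefore has size at most $\beta M^{-\gamma/2}$, and there is no next step once this number of edges is below one. This proves the bound $N_0$.

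Summing over the steps of a batch gives $\tau(W)+\tilde\nu(W)=\bO(B)$, and $\bO(B)$ edges from $W$ to the new interior. The other edges leaving $W$ are bounded by \eqref{eq:inv}. This is Property 1. Property 2 follows from \eqref{eq:inv} and \eqref{eq:dom}.

Property 4 is \eqref{eq:trim} with the second interval, because $\tilde\nu$ counts the surviving edges that are missing from $\tilde H$. For Property 3, use \eqref{eq:small} to choose the side with $\tau(S\cap U^\circ)\le C_b\,c'(S)$. Then apply \eqref{eq:trim} to $S\cap U^\circ$ with the first interval, after halving $\eta$ once more. Here we use that $I\subseteq U^\circ$ and that no edge of $\tilde H$ leaves $U^\circ$.
\end{proof}

The set in Property 3 has $c_H(D)\le(1+\eps)c'(S)$, and it agrees with $S$ on $I$. This has the following consequence.

\begin{lemma}\label{lem:persist}
If $s,t\in I$, then the surviving edges of $H$ alone give $\lambda(s,t)\ge\lambda_H(s,t)-\eps k$.
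\end{lemma}

\subsection{A forest of clusters}
We now cover an arbitrary graph $G$ by interiors. For $W\subseteq V$, let $e(W)$ be the number of edges inside $W$, and let $\|W\|=c(W)+e(W)/h$. Let $R=M^{c\gamma}$ for a sufficiently large absolute constant $c$.

\medskip\noindent
\textsc{Build}$(W)$: If $e(W)\le\|W\|$, each vertex of $W$ becomes a \emph{cluster} by itself. Otherwise let $h_W=\lceil e(W)/\|W\|\rceil\le h$. Partition $G[W]$ into $1/h_W$-expanders, which become the clusters.

For a cluster $U$, let $H_U=G[U]$, and let $\ext_U(v)$ count the edges at $v$ that leave $U$. Both are taken at this moment. Put $\tau_U=\deg_{H_U}/h_W$ and $\tau_U^+=\tau_U+\ext_U$. A one-vertex cluster has $\tau_U=0$, and its interior is always $I_U=U$.

For any other cluster, the application supplies a weight $\omega_U\ge\ext_U$, called the \emph{load}, with $\omega_U(U)\lesssim\tau_U^+(U)$. The exponent in this bound must not depend on $R$. We start Lemma \ref{lem:interior} on $H_U$ with $h_W$ in place of $h$, and with initial damage $\omega_U/R$. Whenever $U$ releases a set $W'$, now or later, we call \textsc{Build}$(W')$. The resulting clusters are children of $U$.
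\medskip

We initialize by calling \textsc{Build} on the set of non-isolated vertices. Every other vertex, including each one that arrives later, is a one-vertex root cluster. A batch is passed to every cluster that it touches. Deleted edges of $H_U$ are deleted there, and an inserted edge adds one unit of damage at each of its ends in $U$. The interiors always partition $V$.

\begin{lemma}\label{lem:forest}
The forest has depth $\bO(b/\gamma)$. Let $B=|E|/h$ for the initialization, and let $B$ be the size for a batch. Apart from computing the loads, the work takes local time $B$. The sum of $\tau_U^+(U)$ over the new clusters is $\lesssim B$. So is the sum of $\|W\|+c_{H_U}(W)+\omega_U(W)+\nu_U(W)$ over all clusters $U$ and the sets $W$ that they release.
\end{lemma}
\begin{proof}
The clusters made directly by \textsc{Build}$(W)$ have $\sum_U\tau_U^+(U)\le M^{o(1)}\|W\|$. Their initial damage is $\lesssim\|W\|/R$ in total. By Property 1 and the choice of $R$, the sets $W'$ released at once satisfy $\sum c_{H_U}(W')\le\|W\|$ and $\sum e(W')\le e(W)/M^\gamma$. For the second bound we used $h_W\le2e(W)/\|W\|$.

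So the recursion has depth $\bO(1/\gamma)$, and the total of $\|\cdot\|$ grows by a factor $M^{o(1)}$ per level of recursion. The whole call therefore meets the claimed bounds with $B=\|W\|$. This also gives the depth of the forest.

An update touches constantly many clusters. Let $W$ be released by an existing cluster $U$. We have $\ext_U\le\omega_U\le R\nu_U$, and $\nu_U$ counts the inserted edges. Property 1 thus bounds all four terms for $W$.
\end{proof}

\section{Query transformation in the whole graph}\label{sec:transform}

We maintain a forest of clusters with loads $\omega_U=\ext_U$. Consider a cluster $U$, and drop the subscript $U$.

When $U$ is created, we compute a Gomory-Hu tree of $H$ and contract its edges of weight at least $k$. We root it so that the subtree of each child of the root has at most half the volume. The vertex sets of these subtrees are the \emph{branches}. By expansion, every branch $Y$ has $\tau(Y)\le c_H(Y)<k$. Fix a vertex $r$ in the root node and put $a_v=\lambda_H(v,r)$. We keep $I$ in a linked list sorted by $a_v$.

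An \emph{event} for $U$ is its creation, including its initial damage, or a later batch. The \emph{edges of the event} are the edges leaving $U$ in the first case, and the updated edges touching $U$ in the second. After an event we do two things.
\begin{enumerate}
\item The event is \emph{large for $U$} if it has at least $\eps k$ edges. In that case we choose $p\in I$ with maximum $a_p$ as the new \emph{proxy} of $U$, and make it a representative. If $I$ is empty, no proxy is needed.
\item Count the edges of the event together with the edges of $H$ that leave the set released in the event. The event is \emph{large for a branch $Y$} if at least $\eps k$ of these touch $Y$. In that case we build a new table for $Y\cap I$.
\end{enumerate}
Theorem \ref{thm:table} applies to $Y\cap I$. Indeed, Property 2 of Lemma \ref{lem:interior} gives
\[c(Y\cap I)\le c_H(Y)+c_H(Y\cap I,U\setminus I)+(R+1)\nu(Y\cap I)\lesssim k,\]
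and similarly $\vol(Y\cap I)\lesssim hk$. Representatives are never withdrawn.

\begin{lemma}\label{lem:step}
Any pair $(s,t)$ can be transformed in constant time with error $\bO(b\eps k)$.
\end{lemma}
\begin{proof}
Assume $s\ne t$. Let $U$ be the cluster whose interior contains $s$, and let $Y$ be the branch of $s$, if there is one. A vertex lies in constantly many clusters, so all membership tests take constant time. We use the first case that applies.

\emph{No event was large for $U$.} The edges touching $U$ differ from those of $H$ in $\bO(b\eps k)$ edges. We answer $\lambda_H(s,t)$ if $t\in U$, and $0$ otherwise.

\emph{The branch $Y$ has a table.} Since $I$ only shrinks, the latest table covers $s$. Fewer than $b\eps k$ edges touching $Y$ have been updated since it was built. We use that table.

In the remaining cases no event was large for $Y$. So all but $\bO(b\eps k)$ of the current edges touching $Y\cap I$ are edges of $H$ inside $I$. Hence
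\begin{equation}\label{eq:quiet}
c(Y'\cap I)\le c_H(Y')+\bO(b\eps k)\qquad\text{for every }Y'\subseteq Y.
\end{equation}

\emph{The vertex $t$ is in $Y\cap I$.} We answer $\lambda_H(s,t)$. Lemma \ref{lem:persist} gives the lower bound. If $\lambda_H(s,t)<k$, the upper bound is \eqref{eq:quiet} for the subtree below the lightest tree edge between $s$ and $t$.

\emph{Otherwise} we return $(a_s,p,t)$, where $p$ is the proxy. When $p$ was chosen, both $s$ and $p$ were in $I$, and $\lambda_H(s,p)\ge\min(a_s,a_p)=a_s$. Fewer than $b\eps k$ edges of $H$ have been deleted since. By Lemma \ref{lem:persist}, $\lambda(s,p)\ge a_s-\bO(b\eps k)$.

We also have $\lambda(s,t)\le a_s+\bO(b\eps k)$. This is trivial if $s$ is in the root node, where $a_s=k$. If not, some subtree $Y'\subseteq Y$ contains $s$ and has $c_H(Y')=a_s$. The set $Y'\cap I$ avoids $t$, so \eqref{eq:quiet} applies. Lemma \ref{lem:proxy} completes the proof.
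\end{proof}

Apply Lemma \ref{lem:step} twice, the second time with the two vertices exchanged. Either the query is answered, or both vertices become representatives.

Each proxy and each table can be charged to $\eps k$ of the edges counted in its event. By Lemma \ref{lem:forest} there are $\lesssim B$ such edges in all, and each is charged at most three times. After rescaling $\eps$, we can state the result of this section.

\begin{theorem}\label{thm:transform}
Under $b$ batches we can maintain a growing set $T$ of representatives with the following properties.
\begin{enumerate}
\item Let $B=|E|/h$ for the initialization, and let $B$ be the size for a batch. The work takes expected local time $B$ and adds $\lesssim B/k$ vertices to $T$.
\item Given $(s,t)$, we find in constant time a triple $(a,s',t')$ with $|\lambda(s,t)-\min(a,\lambda(s',t'))|\le\eps k$, where $s'=t'$ or $s',t'\in T$.
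\end{enumerate}
\end{theorem}

\section{A compact graph for the transformed queries}\label{sec:compact}

We next shrink the graph around its representatives. The static ingredient is the following lemma (proof in Appendix \ref{app}). An edge is \emph{crossing} for a partition if its ends lie in different parts.

\begin{lemma}\label{lem:static}
Let $H$ be a connected graph with at least one edge. Let $\tau\ge\deg_H/h$ be a weight of total $K$ whose values are multiples of $1/h$, and let $q\ge1$. In local time $qK$ we can compute a partition ${\cal P}$ of $V(H)$ and a weight $\zeta$ of total at most $K/q$ with the following properties. There are $\lesssim K$ crossing edges, independently of $q$. For every $S\subseteq V(H)$ there is a union $S'$ of parts with
\[c_H(S')+\tau(S\sd S')\le(1+\eps)c_H(S)+\zeta(S).\]
\end{lemma}

We maintain a second forest of clusters, independent of the one in Section \ref{sec:transform}. For each new cluster $U$ with at least two vertices, we apply Lemma \ref{lem:static} to $H_U$ and $\tau_U^+$, with $h_W$ in place of $h$ and with $q=R$. This gives ${\cal P}_U$ and $\zeta_U$. The load of $v$ is $\ext_U(v)+R\zeta_U(v)$ plus the number of crossing edges at $v$. In particular $\nu_U\ge\zeta_U$ at all times.

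The sets $A\cap I_U$ with $A\in{\cal P}_U$, together with the one-vertex clusters, partition $V$. Let $\hat G$ be the quotient graph obtained by contracting these parts and dropping loops.

\begin{lemma}\label{lem:round}
For every cluster $U$ and every $S\subseteq U$, there is a set $S'\subseteq U$ that splits no part inside $I_U$ and satisfies
\[c'(S')+(\ext_U+\nu_U)(S\sd S')\le(1+\bO(\eps))\,c'(S).\]
\end{lemma}
\begin{proof}
Assume $|U|\ge2$ and let $x=c'(S)$. The claim is invariant under complementing $S$. So we may take $D\subseteq S\cap I^+$ from Property 3 of Lemma \ref{lem:interior}. We have $c_H(D)\le c'(D)+\nu(D)\le(1+\eps)x$ and $\zeta(D)\le\nu(D)\le\eps x$. Lemma \ref{lem:static} gives a union $D'$ of parts of ${\cal P}_U$ with
\[c_H(D')+\tau^+(D\sd D')\le c'(D)+\bO(\eps)x.\]
Hence $c_H(D')+\tau(D')\le(C_b+\bO(1))x$. Property 4 now gives $D''$ with $D'\cap I^+\subseteq D''\subseteq D'$, such that $c'(D'')\le c_H(D')+\bO(\eps)x$ and $\nu(D'')=\bO(\eps)x$.

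Put $S'=(S\setminus D)\cup D''$. Then $S'\cap I=D'\cap I$. Since $D\subseteq I^+$, we have $S\sd S'\subseteq D\sd D''\subseteq D\sd D'$. Also $\nu(S\sd S')\le\nu(D)+\nu(D'')=\bO(\eps)x$. Since $c'(S')\le c'(S\setminus D)+c'(D'')$, the left side of the claim is at most
\[c'(S\setminus D)+c'(D)+\bO(\eps)x=x+2c'(D,S\setminus D)+\bO(\eps)x=(1+\bO(\eps))x.\qedhere\]
\end{proof}

\begin{theorem}\label{thm:quotient}
Under $b$ batches we can maintain a quotient graph $\hat G$ of $G$ with the following properties.
\begin{enumerate}
\item Initialization takes local time $|E|/h$, and $\hat G$ then has $\lesssim|E|/h$ edges. A batch of size $B$ takes local time $B$ and changes $\hat G$ by a batch of size $\lesssim B$.
\item Vertices that arrive after the initialization are never contracted. For any two of them, the mincut value in $\hat G$ is between $1$ and $1+\eps$ times its value in $G$.
\end{enumerate}
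\end{theorem}
\begin{proof}
Every crossing edge produced by \textsc{Build} is counted by the load or by $\ext$ of a new cluster. In a batch, only released vertices change their part, and they move to new vertices of $\hat G$. Let $W$ be released by $U$. An edge touching $W$ that was crossing beforehand is counted by $\omega_U(W)$, by $\nu_U(W)$ or by $c_{H_U}(W)$. So Lemma \ref{lem:forest} bounds the number of changes. We find them by scanning the edges touching $W$, in $\bO(h\|W\|)$ time.

For the second property, take any $S\subseteq V$. Apply Lemma \ref{lem:round} to all root clusters, then to all their children, and so on. A current edge at $v\in U$ that is not an edge of $H_U$ is counted by $\ext_U(v)+\nu_U(v)$. Clusters of equal depth are disjoint. So each depth multiplies $c(S)$ by at most $1+\bO(\eps)$. The descendants of $U$ avoid $I_U$, so the final set is a union of parts. A new vertex is a root cluster by itself and never changes side. The depth is a constant independent of $\eps$, so we may rescale $\eps$. Finally, contraction cannot decrease a mincut value.
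\end{proof}

\section{Data structure for all-pairs mincuts}\label{sec:final}

Assume that $m$ is large and $\eps$ is small. Choose a small constant $\beta>0$, and set $M=m^2$, $h=\lceil m^\beta\rceil$ and $b=\lceil1/\beta\rceil+2$.

\subsection{A stack of graphs for one threshold}
For a threshold $k$, we keep graphs $G=G_0,G_1,\dots$, the last of which has no edges.

\emph{Level $i$} runs Theorem \ref{thm:transform} on $G_i$. For each representative $v$, it creates a new vertex $v^*$ joined to $v$ by $k$ parallel edges. Call the enlarged graph $G_i^+$. The level also runs Theorem \ref{thm:quotient} on $G_i^+$, and the quotient is $G_{i+1}$. This second structure is initialized on $G_i$, and the first vertices $v^*$ reach it in an extra batch. So every $v^*$ counts as a new vertex.

For distinct representatives $u$ and $v$, the mincut between $u^*$ and $v^*$ in $G_i^+$ has value exactly $\lambda_{G_i}(u,v)$. Hence
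\begin{equation}\label{eq:next}
|\lambda_{G_{i+1}}(u^*,v^*)-\lambda_{G_i}(u,v)|\le\eps k.
\end{equation}

By the two theorems, there is a number $R_1=M^{\bO(\gamma)}$ with two properties. A new level has $|E(G_{i+1})|\le R_1|E(G_i)|/h$. A batch of size $B$ on $G_i$ becomes a batch of size at most $R_1B$ on $G_{i+1}$.

At the start we add levels until the last graph has no edges. A batch is passed through all existing levels, and then we again add levels until the last graph has no edges. If $R_1\le\sqrt h$, each such extension needs at most $4/\beta+2$ levels. So there are never more than $\ell=\lceil b(4/\beta+2)\rceil$ levels.

The number $\ell$ does not depend on $\gamma$. We now fix $\gamma$ so small that $R_1^\ell\le\sqrt h$. A batch of size $B\le m$ then has size at most $\sqrt h\,B$ at every level, and all graphs respect the bound $M$. Including the new levels, the batch takes expected time $h^{\bO(1)}B$. Initialization takes expected time $h^{\bO(1)}m$. Both exponents are absolute.

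\subsubsection*{Query algorithm}
Given $(s,t)$, level $0$ returns $(a,s',t')$. If $s'=t'$ we stop. Otherwise we continue at the next level with $(s'^*,t'^*)$. In the last graph, distinct vertices have $\lambda=0$. Let $e_k$ be the minimum of all the numbers $a$ and of the final value of $\lambda$. By Theorem \ref{thm:transform} and \eqref{eq:next}, each level adds an error of at most $2\eps k$. After dividing $\eps$ by $2\ell$, we obtain in constant time a number with
\[|e_k-\min(k,c_{s,t})|\le\eps k.\]

We keep one stack for each power of two $k\le8m$. If $e_1\le1/2$, then $c_{s,t}=0$. Otherwise the condition $e_k>k/2$ holds for the smallest $k$ and fails for the largest. Binary search finds a threshold $k$ with $e_k>k/2$ and $e_{2k}\le k$, using $\bO(\log\log m)$ evaluations. No monotonicity is needed for this. Then $(1/2-\eps)k\le c_{s,t}<2k$, and so $|e_{2k}-c_{s,t}|\le2\eps k\le5\eps c_{s,t}$. We return $e_{2k}$.

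The edges of a cut can also be listed. Attach one new vertex to $s$ and another to $t$, each by $\theta=\lceil2e_{2k}\rceil+1$ parallel edges. Pass this batch through the quotient structures of any one stack. The last graph then has $\bO(\theta\sqrt h)$ edges. A mincut between the two new vertices in it has value at most $(1+\eps)c_{s,t}<\theta$. So the edges of $G$ in this mincut separate $s$ from $t$. Afterwards we undo the batch, by restoring the memory cells that it changed.

Rescaling $\eps$, taking $\beta$ small in terms of $\delta$, and using a single batch gives the following.

\begin{theorem}\label{thm:sens}
Let $\eps,\delta>0$ be constants. An undirected unweighted multigraph with at most $m$ vertices and $m$ edges can be preprocessed in $\bO(m^{1+\delta})$ expected time into an oracle of size $\bO(m^{1+\delta})$. Given any $f\le m$ failures and insertions, the oracle spends $\bO(fm^\delta)$ expected time. It then returns a $(1\pm\eps)$-approximation of the new $c_{s,t}$, for any pair, in $\bO(\log\log m)$ time.
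\end{theorem}

\subsection{An unbounded sequence of updates}
We rebuild everything after every $m$ updates. Suppose $x<m$ updates have arrived since the last rebuild, and write $x=\sum_ix_ih^i$ in base $h$. We keep the structure in the state reached by applying these updates in consecutive blocks of lengths $x_ih^i$, in decreasing order of $i$. The net effect of each block is one batch. There are at most $b-2$ blocks.

When an update arrives, let $h^i$ be the largest power of $h$ that divides the new $x$. We undo the batches of the digits $0,\dots,i$, and apply one batch of size below $h^{i+1}$. For each $i$, this happens at most once per $h^i$ updates. The amortized cost is therefore $h^{\bO(1)}$.

All bounds on sizes and errors hold for every outcome of the sampling in Lemma \ref{lem:region}. Its expected time bound holds conditionally on the entire past. So the updates may depend on earlier answers. We arrive at our main result.

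\begin{theorem}\label{thm:main}
Let $\eps,\delta>0$ be constants. Let $G$ be an undirected unweighted multigraph that undergoes edge insertions and deletions, and always has at most $m$ vertices and $m$ edges. There is a Las Vegas data structure with $\bO(m^{1+\delta})$ space and expected preprocessing time that guarantees the following against an adaptive adversary.
\begin{enumerate}
\item An update takes $\bO(m^\delta)$ expected amortized time.
\item For any distinct $s,t\in V$, a $(1\pm\eps)$-approximation of $c_{s,t}$ is returned in $\bO(\log\log m)$ worst-case time.
\item An $(s,t)$-cut with at most $(1+\eps)c_{s,t}$ edges is listed in $\bO((c_{s,t}+1)m^\delta)$ time.
\end{enumerate}
\end{theorem}

\section{Conclusion}
Up to a factor $1\pm\eps$, the fast lookups of a Gomory-Hu tree survive arbitrary updates, at an arbitrarily small polynomial cost per update. Two questions remain.
\begin{enumerate}
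\item Are the same bounds possible when one update may insert or delete an edge of arbitrary capacity?
\item Can the update time be made polynomial in $\log m$ and $1/\eps$?
\end{enumerate}

\begin{thebibliography}{99}\small
\bibitem{AKL} A. Abboud, R. Kyng, J. Li, D. Panigrahi, M. Probst Gutenberg, T. Saranurak, W. Yuan, W. Yuan. Deterministic almost-linear-time Gomory-Hu trees. FOCS 2025.
\bibitem{ABCP} B. Awerbuch, B. Berger, L. Cowen, D. Peleg. Near-linear time construction of sparse neighborhood covers. SIAM J. Comput. 28(1), 1998.
\bibitem{BP} S. Baswana, A. Pandey. Sensitivity oracles for all-pairs mincuts. SODA 2022. arXiv:2011.03291.
\bibitem{BKP} K. Bhanja, Y. Kenneth-Mordoch, A. Petruschka. An optimal structure for all-pairs nearest mincuts and sensitivity oracles for edge insertions. arXiv:2609.31290.
\bibitem{BPP} K. Bhanja, M. Parter, A. Petruschka. Beyond Gomory-Hu: all-pairs $\times$ all-pairs mincuts in $O(n)$ space. arXiv:2611.06478.
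\bibitem{BHHT} G. Bodwin, B. Haeupler, D E. Hershkowitz, Z. Tan. Simple length-constrained expander decompositions. arXiv:2510.10227.
\bibitem{BCK23} J. van den Brand et al. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
\bibitem{BCK23inc} J. van den Brand et al. Incremental approximate maximum flow on undirected graphs in subpolynomial update time. arXiv:2311.03174.
\bibitem{BCK24} J. van den Brand et al. Almost-linear time algorithms for decremental graphs: min-cost flow from duality. FOCS 2024.
\bibitem{CGHPS} L. Chen, G. Goranci, M. Henzinger, R. Peng, T. Saranurak. Fast dynamic cuts, distances and effective resistances via vertex sparsifiers. FOCS 2020.
\bibitem{Chu} J. Chuzhoy. On vertex sparsifiers with Steiner nodes. STOC 2012.
\bibitem{CGL} J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020.
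\bibitem{GHKMZ} G. Goranci, M. Henzinger, P. Kiss, A. Momeni, G. Z\"ocklein. Dynamic hierarchical $j$-tree decomposition and its applications. arXiv:2601.09139.
\bibitem{GKPZZ} G. Goranci, R. Kyng, M. Probst Gutenberg, Y. Zhao, G. Z\"ocklein. Partially-dynamic all-pairs maxflow and effective resistance via stable sparsifiers. arXiv:2608.26037.
\bibitem{GRST} G. Goranci, H. R\"acke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021.
\bibitem{GH} R. E. Gomory, T. C. Hu. Multi-terminal network flows. J. SIAM 9(4), 1961.
\bibitem{HHT} B. Haeupler, D E. Hershkowitz, Z. Tan. New structures and algorithms for length-constrained expander decompositions. arXiv:2404.13446.
\bibitem{HLS} B. Haeupler, Y. Long, T. Saranurak. Dynamic deterministic constant-approximate distance oracles with $n^\epsilon$ worst-case update time. arXiv:2402.18541.
\bibitem{HI} G. Huisken, T. Ilmanen. The inverse mean curvature flow and the Riemannian Penrose inequality. J. Differential Geom. 59(3), 2001.
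\bibitem{JS} W. Jin, X. Sun. Fully dynamic $s$-$t$ edge connectivity in subpolynomial time. FOCS 2021.
\bibitem{KK} Y. Kenneth-Mordoch, R. Krauthgamer. Faster all-pairs minimum cut: bypassing exact max-flow. arXiv:2511.10036.
\bibitem{KW} S. Kratsch, M. Wahlstr\"om. Representative sets and irrelevant vertices: new tools for kernelization. FOCS 2012.
\bibitem{Mad} A. Madry. Fast approximation algorithms for cut-based problems in undirected graphs. FOCS 2010.
\bibitem{NSW} D. Nanongkai, T. Saranurak, C. Wulff-Nilsen. Dynamic minimum spanning forest with subpolynomial worst-case update time. FOCS 2017.
\bibitem{PW} M. Pilipczuk, M. Wahlstr\"om. Directed multicut is W[1]-hard, even for four terminal pairs. SODA 2016.
\bibitem{Rac} H. R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
\bibitem{RT} P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.
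\bibitem{SW} T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
\bibitem{Tal} K. Talwar. Bypassing the embedding: algorithms for low dimensional metrics. STOC 2004.
\end{thebibliography}

\appendix
\section{Proof of Lemma \ref{lem:static}}\label{app}

In this appendix $V=V(H)$, $c=c_H$, $m$ is the number of edges of $H$, and $\Lambda=4m$. If $m\le M^{4\gamma}K$, the partition into single vertices proves the lemma. So assume $m>M^{4\gamma}K$.

We need three more known results. The first two are deterministic algorithms for graphs with polynomially bounded positive integer lengths.

\begin{fact}[\cite{ABCP}]\label{fact:cover}
There is a constant $a=a(\gamma)\ge2$, which we take to be a power of two, with the following property. For any $r$, we can list in time $\lesssim m$ a family of sets of diameter at most $ar/2$ such that every ball of radius $r$ lies in one of them.
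\end{fact}
\begin{fact}[\cite{HLS}]\label{fact:oracle}
There are a constant $\alpha=\alpha(\gamma)$ and a structure with initialization time $\lesssim m$ that supports a change of an edge length in time $\lesssim1$. Given $u,v$ and $\Delta\ge1$, it either certifies that their distance exceeds $\Delta$ or returns a path between them of length at most $\alpha\Delta$. This takes time $\lesssim\Delta$.
\end{fact}
\begin{fact}[\cite{BHHT}]\label{fact:greedy}
Let a graph on $n'$ nodes be the union of a sequence of matchings. Suppose that the ends of each edge are more than $p$ hops apart in the union of the earlier matchings. Then the graph has $\bO(p\,n'^{\,1+2/p})$ edges.
\end{fact}

\subsection{Patchworks}
A \emph{patchwork} is a partition of $V$ into \emph{patches}, together with a partition of each patch into at most $N$ \emph{cells}. Here $N$ is a constant fixed below. Edges between patches are \emph{border edges}. Let $w(v)$ be $\tau(v)$ plus the number of border edges at $v$. For $S\subseteq V$ define
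\[\mis(S)=\sum_{\text{cells }A}\min(w(A\cap S),w(A\setminus S)).\]

\begin{lemma}\label{lem:canon}
Given a patchwork, we can compute in time $\lesssim m$ a set of at most $(2^N+1)w(V)$ edges with the following property. For every $S$, it contains all edges leaving some set $S'$ with $c(S')+\tau(S\sd S')\le c(S)+2\,\mis(S)$.
\end{lemma}
\begin{proof}
For each patch $P$ and each union $A$ of its cells, compute a set $C_{P,A}\subseteq P$ that minimizes $c_{H[P]}(C)+w(C\sd A)$. Comparing with $C=\emptyset$ shows that its cut in $H[P]$ has at most $w(P)$ edges. Output these cuts and the border edges.

Given $S$, let $A_P$ be the union of the cells of $P$ that have most of their weight in $S$. Let $S'=\bigcup_PC_{P,A_P}$. By minimality and the triangle inequality,
\[c_{H[P]}(S'\cap P)+w((S\sd S')\cap P)\le c_{H[P]}(S\cap P)+2w((S\cap P)\sd A_P).\]
Sum over all patches. A border edge that is cut by $S'$ but not by $S$ has an end in $S\sd S'$, so it is paid for by $w-\tau$.
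\end{proof}

We shall find a few patchworks for which $\mis(S)$ is small on average, for all $S$ at once.

\subsection{A patchwork for given edge lengths}

\begin{lemma}\label{lem:metric}
For every constant $\xi\in(0,1)$ there are a constant $N$ and integers $1\le\rho\le r_0\le\Lambda/K$, with $\Lambda/\rho\lesssim K$, such that the following holds. Given positive integer lengths $\ell$ of total at most $\Lambda$, we can compute a patchwork in time $\lesssim m$. Each cell $A$ comes with a power of two $\Delta_A\in[\rho,r_0]$ that bounds its diameter in $H$, and
\begin{enumerate}
\item $\sum_A\Delta_Aw(A)\le81\xi\Lambda$, so that $w(V)\lesssim K$;
\item each border edge can be assigned a path through it of length at least $2\rho$, with every edge lying on at most $\chi=\bO(\log M)$ of these paths.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L$ be a power of four that is sufficiently large in terms of $a,\xi,\gamma$. Put $N=L^{1/\gamma}$ and $J=\lceil\log_NM\rceil$. Let $r_0$ be the largest power of two not exceeding $\xi\Lambda/K$. Put
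\[r_j=r_0L^{-j},\qquad\sigma_j=\sqrt L\,r_j,\qquad\rho=r_{2J}.\]
Since $L^{2J}\le L^2M^{2\gamma}$, we have $\rho\ge1$ and $\Lambda/\rho\lesssim K$. Write $d$ for distance in $H$, and $B(v,r)$ for a ball.

\emph{Portals.} Fix $p\in\{J+1,\dots,2J\}$. For $0\le j\le p$, apply Fact \ref{fact:cover} with radius $r_j$. Among the sets with at least $N^{p-j}$ vertices, choose a maximal disjoint family, and pick one point from each chosen set. If $|B(v,r_j)|\ge N^{p-j}$, then $v$ is within $ar_j$ of a point picked for $j$.

The \emph{scale} of $v$ is the least $j$ such that $v$ is within $ar_j$ of a point picked for $j$. It lies between $1$ and $p$. The set $Q_j$ of \emph{portals} consists of the points picked for $j$ that are within $ar_j$ of a vertex of scale $j$. By minimality of the scale, every $u\in Q_j$ satisfies
\begin{equation}\label{eq:critical}
|B(u,ar_j)|\ge N^{p-j}\quad\text{and}\quad|B(u,r_{j-1}/2)|<N^{p-j+1}.
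\end{equation}
A ball of radius $r_{j-1}/5$ therefore contains fewer than $N$ points of $Q_j$. Indeed, if $u$ is one of them, then the disjoint chosen sets of all of them lie in $B(u,r_{j-1}/2)$.

Let $E_j$ be the set of edges that have an end $v$ with $d(v,Q_j)\le\sigma_j$. By \eqref{eq:critical}, such an end has $N^{p-j}\le|B(v,r_{j-1}/4)|<N^{p-j+1}$. For fixed $v$ and $j$, this holds for at most one $p$. So the sum of $\ell(E_j)$ over all $p$ and $j$ is at most $4J\Lambda$. We try all $J$ values of $p$ and keep one with
\begin{equation}\label{eq:budget}
\sum_j\ell(E_j)\le4\Lambda.
\end{equation}
Indices $j$ with $Q_j=\emptyset$ are skipped from now on.

\emph{Cuts in an annulus.} Let $D$ be the distance in $H$ from some set, and let $H'$ be a subgraph. Let $F(y)$ be the sum, over the edges $uv$ of $H'$, of the length of the part of $[0,y]$ that lies between $D(u)$ and $D(v)$. For $y<y'$, a \emph{$(y,y')$-cut} is a minimum cut of $H'$ that contains $\{D\le y\}$ and avoids $\{D\ge y'\}$. By averaging over level sets, it has at most $(F(y')-F(y))/(y'-y)$ edges. By Menger's theorem, its edges lie on distinct edge-disjoint paths of length at least $y'-y$, all of whose edges touch $\{D<y'\}$.

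\emph{Separating the scales.} Take $D=d(\cdot,Q_j)$ and $H'=H$. Then $F(\sigma_j)\le\ell(E_j)$. There are at least $1/\xi$ powers of two in $[ar_j,\sigma_j/2]$. For one of them, say $y_j$, the $(y_j,2y_j)$-cut $X_j$ has
\[c(X_j)\le\xi\ell(E_j)/y_j.\]
The set $X_j$ contains all vertices of scale $j$. So the sets $V_j=X_j\setminus\bigcup_{i<j}X_i$ partition $V$. Assign each vertex of $V_j$ to its nearest point of $Q_j$, which is at distance less than $2y_j\le\sigma_j$. Put $\Delta_j=4y_j$. These numbers lie in $[\rho,r_0]$ and decrease with $j$.

\emph{Splitting a scale into patches.} Process the portals $u\in Q_j$ one at a time. Take $D=d(\cdot,u)$, and let $H'$ be induced by the vertices of $V_j$ that are not yet in a patch. Put $F_0=F(r_{j-1}/10)/N$. Find a positive multiple $y$ of $\sigma_j$, with $y+\sigma_j\le r_{j-1}/10$, such that
\[F(y+\sigma_j)-F(y)\le\xi\,(F(y)+F_0).\]
Such a $y$ exists. Otherwise $F+F_0$ would grow by a factor $(1+\xi)^{\sqrt L/10-2}>N+1$ within this range, which is impossible. The $(y,y+\sigma_j)$-cut becomes a patch.

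Every vertex of $V_j$ ends up in a patch. The cells of a patch are the classes of its vertices that share an assigned portal. These portals are within $r_{j-1}/5$ of $u$, so there are fewer than $N$ cells. We set $\Delta_A=\Delta_j$ for each of them.

An edge that contributes to $F(y)$ belongs to $E_j$ and is absent from all later graphs $H'$. So the values $F(y)$ sum to at most $\ell(E_j)$. An edge contributes to $F(r_{j-1}/10)$ for fewer than $2N$ portals. So the values $F_0$ sum to at most $2\ell(E_j)$. Hence at most $3\xi\ell(E_j)/\sigma_j$ border edges lie inside $V_j$.

\emph{The two properties.} An edge between $V_i$ and $V_j$ with $i<j$ leaves $X_i$, and both its ends have $\Delta\le\Delta_i$. Using $\Delta_j\le2\sigma_j$ and \eqref{eq:budget},
\[\sum_A\Delta_Aw(A)\le r_0K+\sum_j2\Delta_j\Bigl(\frac{\xi\ell(E_j)}{y_j}+\frac{3\xi\ell(E_j)}{\sigma_j}\Bigr)\le\xi\Lambda+20\xi\cdot4\Lambda.\]
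The Menger paths give the second property. An edge lies on at most $2N+1$ of them per scale. Likewise, an edge takes part in $\bO(N)$ shortest-path and mincut computations per scale, which gives the running time.
\end{proof}

\subsection{Linking the cells}
Given a patchwork, place $hw(v)$ \emph{tokens} at each vertex $v$. Of these, $h\tau(v)$ are \emph{permanent}, and $h$ belong to each border edge at $v$. On the tokens of each cell, build an explicit graph with maximum degree $d_0$ and edge expansion $\phi_0$, where $d_0$ and $\phi_0>0$ are absolute constants. Its edges are called \emph{links}. Then
\begin{equation}\label{eq:links}
\mis(S)\le\frac{1}{\phi_0h}\cdot\#\{\text{links with exactly one end in }S\}.
\end{equation}

\begin{lemma}\label{lem:link}
Given positive integer lengths $\ell_0$ of total at most $2m$, we can compute in local time $qK$ a patchwork with $w(V)\lesssim K$, and paths in $H$ for all but $z_0=\phi_0hK/(4q)$ of its links. Each edge lies on $\lesssim h$ of the paths, independently of $q$. The total $\ell_0$-length of the paths is at most $C\xi hm$, where $C$ depends only on $\gamma$.
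\end{lemma}
\begin{proof}
\emph{The algorithm.} Let $g=3/\gamma+4$, and let $\kappa=h\lceil M^{c\gamma}\rceil$ for a large absolute constant $c$. Start with $\ell=\ell_0$. An \emph{attempt} computes the patchwork of Lemma \ref{lem:metric} for $\ell$, and then routes its links in \emph{passes}.

Suppose that $z$ links are still unrouted. If $z\le z_0$, we stop with success. Otherwise a pass starts with lengths $\ell'=\ell$ and considers these links one by one. For a link in cell $A$, we query Fact \ref{fact:oracle} with the bound $g\Delta_A$. If a path is returned, we make it simple and use it. If not, the link \emph{fails}. After every $\kappa$ uses of an edge in the pass, its length $\ell'$ is doubled.

If at most $z/2$ links fail, the next pass handles them. If more fail, we set $\ell=\ell'$, abandon the attempt, and start a new one.

A successful attempt has $\bO(\log M)$ passes. In a pass, an edge is used only while its length is at most $\alpha gr_0$, hence $\bO(\kappa\log M)$ times. The total length of the paths is at most $\alpha gd_0h\sum_A\Delta_Aw(A)$. This gives the stated bounds. Since $r_0\le2h$, an attempt takes local time $K$. It remains to show that the total of $\ell$ never exceeds $\Lambda$, and that $\lesssim q$ attempts are abandoned.

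A doubling adds at most a $1/\kappa$ fraction of the length paid by the last $\kappa$ uses of that edge. So a pass with $z$ links adds total length at most
\begin{equation}\label{eq:added}
z\alpha gr_0/\kappa.
\end{equation}
Suppose that attempts $1,\dots,t$ were abandoned, and that each began with total length at most $\Lambda$. Let $z_i$ be the number of links in the last pass of attempt $i$. We claim that
\begin{equation}\label{eq:claim}
z_1+\dots+z_t\lesssim hK,
\end{equation}
with an exponent that does not depend on $c$. We have $r_0K\le\Lambda$. So for large $c$, \eqref{eq:added} and \eqref{eq:claim} show that the total increase is at most $\Lambda/2$. By induction, every attempt begins with total length at most $\Lambda$. Since $z_i>z_0$, we also get $t\lesssim q$.

\emph{Proof of \eqref{eq:claim}.} The tokens differ between attempts, so we map them into a fixed set of \emph{anchors}. Let $\ell^*$ be the lengths at the start of attempt $t$. Each permanent token has $\rho$ anchors at its own vertex. Each edge $e$ has $2h\chi\ell^*(e)$ anchors at each of its ends. The number of anchors is $n'\le hK\rho+4h\chi\Lambda\lesssim hK\rho$.

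Consider attempt $i$ and a token of a border edge. Follow the path assigned to that edge from the token, in a direction in which it has length at least $\rho$. Stop as soon as the length reaches $\rho$. We call this subpath the \emph{tail} of the token. An edge lies in at most $2h\chi$ tails. So we can give each such token $\rho$ anchors of its own, taken from the near ends of the edges of its tail. They are within distance $\rho$ of the token.

Call the token \emph{stretched} if its tail gains more than $\rho$ in length during the last pass. By \eqref{eq:added} and $r_0/\rho\lesssim1$, the number of stretched tokens is at most
\[\frac{2h\chi\,z_i\alpha gr_0}{\kappa\rho}\le\frac{z_i}{4d_0}\]
when $c$ is large. So at least $z_i/4$ failed links have no stretched end. Among them is a matching of at least $z_i/(8d_0)$ links.

Replace each link of this matching by $\rho$ disjoint pairs that match the anchors of its two ends. Label these pairs with the number $\Delta=\Delta_A\ge\rho$ of the link. Such a pair was at distance at most $3\Delta$ before attempt $i$. After attempt $i$, it is at distance more than $(g-4)\Delta=3\Delta/\gamma$.

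Fix a label $\Delta$. Lengths only grow from one attempt to the next. So all pairs with this label from later attempts were at distance at most $3\Delta$ just after attempt $i$. Hence the two anchors of a pair from attempt $i$ cannot be joined by $1/\gamma$ or fewer later pairs. Fact \ref{fact:greedy}, applied in reverse order of time, bounds the number of pairs with label $\Delta$ by $\bO(n'^{\,1+2\gamma}/\gamma)\lesssim hK\rho$. There are $\bO(\log M)$ labels, and at least $\rho\sum_iz_i/(8d_0)$ pairs in all. This proves \eqref{eq:claim}.
\end{proof}

\subsection{Averaging over patchworks}
Put $\xi'=\eps\phi_0/6$, and choose $\xi$ with $C\xi\le\xi'$. We call Lemma \ref{lem:link} in rounds. Let $u_i(e)$ be $1/h$ times the number of paths through $e$ in round $i$. Let $u_{\max}\lesssim1$ be the upper bound on these numbers given by the lemma.

In round $i$, let $p_e$ be the probability distribution on edges proportional to $\exp(\sum_{i'<i}u_{i'}(e)/u_{\max})$. We use the lengths $\ell_0(e)=\lceil mp_e\rceil$. Then $\sum_ep_eu_i(e)\le\xi'$. Since $e^x\le1+2x$ on $[0,1]$, a round multiplies the sum of the exponentials by at most $1+2\xi'/u_{\max}$. After $t=\lceil u_{\max}\ln M/\xi'\rceil\lesssim1$ rounds, every edge therefore satisfies
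\[\frac1t\sum_iu_i(e)\le\frac{u_{\max}\ln m}{t}+2\xi'\le\frac{\eps\phi_0}{2}.\]

For each unrouted link of each round, add $2/(\phi_0ht)$ to $\zeta$ at both its ends. Then $\zeta(V)\le4z_0/(\phi_0h)=K/q$. A link with exactly one end in $S$ is either unrouted, or its path uses an edge leaving $S$. By \eqref{eq:links}, the average of $2\,\mis(S)$ over the $t$ patchworks is at most $\eps c(S)+\zeta(S)$.

Remove from $H$ the edges given by Lemma \ref{lem:canon} for all $t$ patchworks, and let ${\cal P}$ consist of the connected components that remain. There are $\lesssim K$ crossing edges. For any $S$, take the patchwork with the least $\mis(S)$. The set $S'$ of Lemma \ref{lem:canon} is a union of parts of ${\cal P}$, and it satisfies
\[c(S')+\tau(S\sd S')\le(1+\eps)c(S)+\zeta(S).\]
This proves Lemma \ref{lem:static}. \qed

\end{document}
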